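\documentclass[12pt,a4paper,oneside]{book}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{iconj}{Conjecture}
\newtheorem{ithm}[iconj]{Theorem}
\newtheorem{icor}[iconj]{Corollary}
\theoremstyle{definition}
\newtheorem{irem}[iconj]{Remark}
\newtheorem{iex}[iconj]{Example}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{pkt}[Theorem]{}
\newtheorem{construction}[Theorem]{Construction}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
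\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\End}{{\rm End}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Nm}{{\rm N}_{\Phi}}

\title{Cyclic coverings of large prime degree\\ with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}\addcontentsline{toc}{chapter}{Introduction}
\markboth{Introduction}{Introduction}

We determine all cyclic covers of $\bP^1$ with complex multiplication ($CM$) whose degree is a
prime that is large compared with the number of branch points. Here a curve has $CM$ if its
Jacobian is of $CM$ type.

Such curves are the input of the constructions of Calabi-Yau manifolds with $CM$ by E. Viehweg and
K. Zuo \cite{VZ} and by J. C. Rohde \cite{Ro}. They are also the classical test case for the
conjecture of R. Coleman \cite{Co}, whose corrected form reads:

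\begin{iconj}
In each genus $g\geq 8$ only finitely many complex curves have $CM$.
\end{iconj}

\begin{irem}
Families of cyclic covers of genus $4\le g\leq 7$ with infinitely many $CM$ fibers are given in
\cite{DeJN}, \cite{VZ} and \cite{Ro}. B. Moonen \cite{Mo} proved that exactly twenty families of
cyclic covers yield special subvarieties. Finiteness for superelliptic curves is studied in
\cite{CLZ}, and a recent preprint of J. Chen \cite{Ch} gives a proof of the conjecture for
$g\geq 1000$. These finiteness results rest on the Andr\'e-Oort theorem. They concern one genus at
a time, and they do not say which curves have $CM$. Explicit lists are known under the additional
assumption that the curve has many automorphisms (see \cite{MP} and \cite{OS}).
\end{irem}

In \cite{Ro}, Theorem 2.4.4, it is shown that the cyclic covers defined by $x^b(x^m-1)^c$ have
$CM$, because they are dominated by Fermat curves. We prove a converse. Let $T_m$ denote the
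Chebyshev polynomial with $T_m(\cos t)=\cos mt$.

\begin{ithm}\label{main}
For each $N\geq 3$ there is a number $p_0(N)$ with the following property. Let $p>p_0(N)$ be a
prime and $C\to\bP^1$ be a cyclic cover of degree $p$ with $N$ branch points. Then the following
statements are equivalent:
\begin{enumerate}
\item The curve $C$ has complex multiplication.
\item The curve $C$ is dominated by a Fermat curve.
\item For a suitable coordinate $x$ on $\bP^1$ and suitable integers $m\geq 1$, $b$, $c$, the
cover is given by $y^p=F(x)$, where $F$ is one of the functions
\begin{equation}\label{list}
x^b(x^m-1)^c,\qquad x^b(x^2-1)^c(x^2+1)^{-b-c},\qquad (T_m(x)\pm1)^c.
\end{equation}
\end{enumerate}
\end{ithm}

The bound $p_0(N)$ depends neither on the branch indices nor on the branch points. In particular
we assume nothing about the height or the field of definition of these points.

\begin{iex}
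With four branch points and large $p$, the only covers with $CM$ are
$$y^p=x^b(x^2-1)^c,\qquad y^p=x^3-1,\qquad y^p=(x-2)(x^2+x-1)^2.$$
This fails for $p=5$ and $p=7$, where the family $y^p=x(x-1)(x-\lambda)$ has a dense set of $CM$
fibers.
\end{iex}

By inspection of \eqref{list}, one obtains:

\begin{icor}
Let $N\geq 4$ and let $p>p_0(N)$ be a prime.
\begin{enumerate}
\item The number of $CM$ fibers in the family of degree $p$ covers with $N$ branch points and
given branch indices is bounded in terms of $N$ alone. If the branch indices are pairwise
different, there is no $CM$ fiber at all.
\item Let $f\in\C[x]$ be separable of degree $m=N-1$. Then $y^p=f(x)$ has $CM$ if and only if $f$
is $x^m-1$, $x(x^{m-1}-1)$ or $T_m(x)$, up to an affine substitution and a constant factor.
\end{enumerate}
\end{icor}

\begin{irem}
Our proof is by contradiction and gives no value for $p_0(N)$. We do not treat composite degrees,
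and we do not settle Coleman's conjecture in the range $8\leq g<1000$. We use neither \cite{Ch} nor
the Andr\'e-Oort theorem.
\end{irem}

The main idea is the following. An eigenspace in the cohomology of a $CM$ cover has only $2^{N-2}$
subspaces which are stable under the complex multiplication. The Frobenius map at one fixed
auxiliary prime $\ell$ carries the Hodge filtrations of many other eigenspaces into this finite
set. It depends analytically on the local exponents. Hence the resulting coincidences hold for
all exponents, and they become a condition on the monodromy of a single rational function.

In Chapter 1 we fix the notation. In Chapter 2 we show that morphisms of Hodge structures which
exist for all exponents are given by correspondences. In Chapter 3 we classify the rational
functions which satisfy our monodromy condition. Chapter 4 bounds the number of fibers joined to a
given fiber by an isogeny of bounded norm. We use this in Chapter 5 to show that the branch
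points of a $CM$ cover have bounded ramification and do not collide at $\ell$. These two facts make
the argument uniform in the branch points. Chapter 6 contains the Frobenius argument and finishes
the proof.

Several ideas are borrowed. The analytic dependence of Frobenius on the exponents is the Boyarsky
principle of B. Dwork \cite{Dw}. Galois conjugates of $CM$ points are compared by small isogenies
in the work of B. Edixhoven \cite{Ed}. The surfaces of Chapter 2 are those of L. Berger \cite{Be}
and D. Ulmer \cite{Ul}, and the argument with vanishing moments is familiar from the polynomial
moment problem (see \cite{PM}). In Chapter 4 we use an observation of J. W. S. Cassels \cite{Ca}.
For Chebyshev polynomials as a source of $CM$ curves see \cite{TT}.

\chapter{Cyclic covers of the projective line}

In this chapter we recall some known facts, prove the easy implications of Theorem \ref{main} and
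set up the proof of the remaining one.

\section{The eigenspaces}

For $N=3$ every cover has the form $y^p=x^b(x-1)^c$. Hence let $N\geq 4$ and $n=N-2$. Let $\sM$ be
the space of tuples $a=(a_1,\ldots,a_N)$ of distinct points of $\bP^1$ with $a_1=0$, $a_2=1$ and
$a_N=\infty$. We put $U_a=\bP^1\setminus\{a_1,\ldots,a_N\}$. For $d\in\Z^N$ with $\sum d_i=0$ and
$p\nmid d_i$, let $C_a$ be the smooth projective curve given by
$$y^p=\prod_{i<N}(x-a_i)^{d_i}.$$
Its Jacobian $J_a$ carries an action of $\Z[\zeta]$, where $\zeta=e^{2\pi i/p}$. For a vector $v$
and a set $S$ of indices we write $v_S=\sum_{i\in S}v_i$.

\begin{pkt}
Let $\mu\in(\C\setminus\Z)^N$ with $\sum\mu_i=h+1$, where $h\in\{0,\ldots,n\}$. We put
$$w_\mu=\prod_{i<N}(x-a_i)^{-\mu_i},\qquad
D(a,\mu)=\Omega^1(U_a)w_\mu\,/\,d\big(\sO(U_a)w_\mu\big).$$
This space depends only on $\mu$ modulo $\Z^N$. It has the basis $x^kw_\mu dx$ with $0\leq k<n$.
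Let $\Fil(a,\mu)$ be the span of the first $h$ basis vectors. This subspace depends on $\mu$
itself. The change of basis from $\mu$ to $\mu+\lambda$, where $\lambda\in\Z^N$, is rational in
$(a,\mu)$ over $\Q$.

Let $s\in(\R/\Z)^N$ with $\sum s_i=0$ and all $s_i\neq0$, and let $\langle s\rangle\in(0,1)^N$ be its
representative. Then $D(a,\langle s\rangle)$ is the cohomology of a unitary local system of rank
one, and $\Fil(a,\langle s\rangle)$ is its part of type $(1,0)$. For $s=jd/p$ with $0<j<p$ one obtains
the eigenspaces of $H^1(C_a,\C)$ (see \cite{DM}, \S2, and \cite{Ro}, Chapter 2).
\end{pkt}

\section{Covers with complex multiplication}

\begin{lemma}\label{easy}
In Theorem \ref{main} one has $(3)\Rightarrow(2)\Rightarrow(1)$ for every $p$.
\end{lemma}
\begin{proof}
For the first function in \eqref{list} put $t=x^m$ and $k=mp$. For the second one put
$t=(x^2-1)^2/(x^2+1)^2$ and $k=2p$. In both cases $\C(C)$ is contained in
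$\C(t^{1/k},(1-t)^{1/k})$. The third case reduces to the first one by $2x=z+z^{-1}$, since
$2(T_m(x)\pm1)=z^{-m}(z^m\pm1)^2$. The second implication is \cite{Ro}, Lemma 2.4.3.
\end{proof}

\begin{pkt}\label{stable}
Assume that $C_a$ has $CM$. Then $a\in\sM(\bar\Q)$ by Torelli's theorem. We choose a maximal
commutative subalgebra $E\subset\End(J_a)\otimes\Q$ which contains $\Q(\zeta)$ and is stable under
the Rosati involution. It is a product of $CM$ fields of total degree $n$ over $\Q(\zeta)$. Each
eigenspace of $H^1(C_a)$ is a sum of $n$ lines, on which $E$ acts by different characters. Thus it
has exactly $2^n$ subspaces stable under $E$, and the Hodge filtration is one of them.
\end{pkt}

\section{The limit torus}

Assume from now on that $(1)\Rightarrow(3)$ fails for $N$. Then we have an infinite sequence of
primes $p$, each with a vector $d$ and a $CM$ cover $C_a$ which is not on the list. ``Large $p$''
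always refers to this sequence.

\begin{construction}\label{torus}
We pass to a subsequence such that each $\lambda\in\Z^N$ satisfies $\lambda\cdot d\equiv0$ mod $p$
either for all large $p$ or for no large $p$. The vectors of the first kind form a saturated
lattice $\Lambda$. Let $L=\Lambda^\perp\subset\Z^N$ and $\T=L_\R/L$. For large $p$ we may change
$d$ modulo $p$ such that $d\in L$. By Weyl's criterion, the groups $H_p=\Z\cdot d/p$ become
equidistributed in $\T$. We put
$$\Delta(s)=\prod_S\big(1-e^{2\pi is_S}\big),$$
where $S$ runs through the sets for which $s_S$ does not vanish identically on $\T$. These include
the sets with one element. For large $p$ the function $\Delta$ has no zero on $H_p\setminus\{0\}$.

We fix $\nu\in L$ such that each linear relation for $\nu$ with coefficients in $\{0,\pm1,\pm2\}$
belongs to $\Lambda$. Then we define the rational function
$$f_a=\prod_{i<N}(x-a_i)^{\nu_i}.$$
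Its degree does not depend on $p$.
\end{construction}

\begin{pkt}\label{dense}
A \emph{chamber} is a connected component of $\{s\in\T:\mbox{all }s_i\neq0\}$. We identify it by
$s\mapsto\langle s\rangle$ with a convex open subset of an affine space $\lambda+L_\R$, where
$\lambda\in\Z^N$. There are finitely many chambers.

Fix a non-empty open subset $\Omega$ of a chamber and a prime power $\ell^k$. For large $p$ the
points $\langle s\rangle$ with $s\in H_p\cap\Omega$ meet every class of $\lambda+L\otimes\Z_\ell$
modulo $\ell^k$. Indeed, by equidistribution each coset of $\ell^k(L+\Z d/p)$ in $\lambda+L_\R$ meets
$\Omega$.
\end{pkt}

\chapter{Hodge classes and correspondences}

In this chapter we consider fixed rational functions and let the exponent vary.

\section{The constituents of a rational function}

Let $F$ be a non-constant rational function and $U=F^{-1}(\C^*)$. By critical points and critical
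values we mean those of $F:U\to\C^*$. The monodromy group $G$ acts on a general fiber $\Sigma$.
The irreducible summands $\rho$ of $\C^\Sigma$ are the \emph{constituents} of $F$. One has
$F_*\C=\bigoplus j_*\rho$, where $j$ denotes the inclusion of a suitable open subset. Let $g_t$ be
the local monodromy at $t$. We call $t\in\C^*$ a singular point of $\rho$ if $\rho(g_t)\neq1$, and
we put
$$\chi(\rho)=\sum_{t\in\C^*}{\rm rank}\big(\rho(g_t)-1\big).$$
Let $\sL$ be the local system of rank one over the field $\C(q)$ on $\C^*$ with monodromy $q$. Then
$$H(F):=H^1(U,F^*\sL)=\bigoplus H(\rho),\qquad H(\rho):=H^1(\C^*,j_*\rho\otimes\sL),$$
and $H(\rho)$ has dimension $\chi(\rho)$. A \emph{translate} of $\rho$ is its image under
$t\mapsto ct$ for some $c\in\C^*$.

\begin{lemma}\label{connected}
Join two critical values if they are singular points of a common constituent. The resulting graph
is connected.
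\end{lemma}
\begin{proof}
Otherwise we split the critical values into two non-empty sets which are not joined. Let $G_1$ and
$G_2$ be the normal subgroups generated by their local monodromies. Each constituent is trivial on
one of these groups. Hence $\C^\Sigma$ is the sum of the two spaces of invariants. But the orbits
of $G_i$ have a common size $\geq2$. Thus both spaces have dimension at most $|\Sigma|/2$, and both
contain the constants. This is a contradiction.
\end{proof}

\section{Morphisms which exist for all exponents}

Let $F'$ be a second rational function. An irreducible component of the curve $F'(y)=cF(x)$ in
$U\times U'$ induces a morphism $(cF)_*\C\to F'_*\C$. Hence it induces a map $H(F)\to H(F')$, which
is well defined up to a power of $q$.

\begin{proposition}\label{corr}
Let $Y:H(F)\to H(F')$ be $\C(q)$-linear. Assume that its specializations at almost all roots of
unity respect the Hodge decompositions. Then $Y$ is a $\C(q)$-linear combination of maps induced by
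components of curves $F'(y)=cF(x)$.
\end{proposition}

For the proof we need a supply of holomorphic forms.

\begin{lemma}\label{forms}
Let $\W=\W^{1,0}\oplus\W^{0,1}$ be an irreducible polarized complex variation of Hodge structures on
a Zariski open subset of $\C^*$ with quasi-unipotent local monodromy. Assume that $\W^{1,0}\neq0$
and that the local monodromy at some point of $\C^*$ is not trivial. Then there is a holomorphic
$1$-form $\omega\neq0$ with values in $\W^{1,0}$ such that $t^s\omega$ is square integrable for all
$s$ in some open interval.
\end{lemma}
\begin{proof}
By the norm estimates of \cite{Sch}, the bundle $\W^{1,0}$ extends to $\bP^1$ such that at each
puncture it has a frame with norms $|z|^\alpha|\log|z||^{k/2}$, where $\alpha\in[0,1)$ and
$|k|\leq1$. The parabolic degree $\delta=\deg+\sum\alpha$ is a positive multiple of the squared
$L^2$-norm of the Higgs field. A square integrable form may have a simple pole exactly in the
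directions with $\alpha>0$. Hence the sheaf of square integrable forms has Euler characteristic
$$\delta+\sum_{\alpha>0}(1-\alpha)-{\rm rank}\,\W^{1,0}.$$
The twist by $t^s$ shifts the weights at $0$ and $\infty$ by $\pm s$ modulo 1 and leaves $\delta$
unchanged. Thus the average of the Euler characteristic over $s\in[0,1]$ is
$\delta+\sum(1-\alpha)$, where the sum now runs over the positive weights at points of $\C^*$. If
this number were zero, $\W=\W^{1,0}$ would be unitary with trivial local monodromy on $\C^*$. So it
is positive. Since the sheaf is locally constant in $s$ outside a discrete set, it has a section for
all $s$ in some interval.
\end{proof}

\begin{proof}[Proof of Proposition \ref{corr}]
Let $g=F'(y)/F(x)$. By duality and the K\"unneth formula, $Y$ is a class
$\Gamma\in H^2(U\times U',g^*\sL)$. Almost all of its specializations at roots of unity have type
$(1,1)$.

We resolve the indeterminacies of $g$ on $\bP^1\times\bP^1$ by toric blowing ups and remove the
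fibers over $0$ and $\infty$. This yields a proper map $g:X\to\C^*$. The complement of $U\times U'$
in $X$ consists of disjoint copies of $\C^*$, on which $g$ is a power map. Hence it does not
contribute to the cohomology of $g^*\sL$. The two removed fibers are connected, so the finite part
of the Stein factorization of $g$ is a power map, too. Let $\V=R^1g_*\C$ on the set $B$ of regular
values. By the decomposition theorem (see \cite{Zu}, \S15), $H^2(X,g^*\sL)$ is the direct sum of
$H^1(\C^*,j_*\V\otimes\sL)$ and a space spanned by components of fibers. We have to show that the
first component of $\Gamma$ vanishes.

By \cite{De}, $\V$ is a direct sum of irreducible complex variations $\W$. Let $\Gamma_\W$ be the
corresponding component. If $\W$ has no local monodromy on $\C^*$, its cohomology vanishes.
Otherwise we may assume that $\W^{0,1}\neq0$, after replacing $\Gamma$ and $\W$ by their complex
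conjugates. Lemma \ref{forms} yields a form $\omega$ for the dual variation $\W^\vee\subset\V$. For
rational $s$ in an interval, $t^s\omega$ is a square integrable holomorphic 2-form on a product of two
cyclic covers. Hence it pairs to zero with classes of type $(1,1)$. It also pairs to zero with
components of fibers.

After clearing denominators, Poincar\'e duality represents $\Gamma_\W$ by a compact 1-cycle $\gamma$
on $\exp^{-1}(B)\subset\C$ with coefficients in $\W$. The pairing with $t^s\omega$ is
$\int_\gamma e^{sz}\omega$. This entire function of $s$ vanishes on a set with accumulation
points. Hence $\int_\gamma z^k\omega=0$ for all $k\geq0$.

We write $\gamma$ as a sum of loops with coefficients $u_i$. The $i$-th loop runs from a base point
along an arc to a puncture $z_i$, around $z_i$, and back. The arcs meet only in the base point.
The coefficient on the $i$-th arc is $v_i=(1-g_{z_i})u_i$. By the norm estimates, the value of
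$\omega$ on a flat section is $O(|z-z_i|^{-1+\epsilon})$ for some $\epsilon>0$. So we can shrink the
circles around the $z_i$. The forms $\langle v_i,\omega\rangle$ then define a finite measure on a
tree in $\C$, which annihilates all polynomials. By Mergelyan's theorem this measure is zero. The
flat sections annihilated by $\omega$ form a proper local subsystem of $\W$. Hence $v_i=0$ for all
$i$. Thus $\gamma$ is a sum of small circles with invariant coefficients, and these vanish in the
cohomology of $j_*\W\otimes\sL$.
\end{proof}

\chapter{Rational functions with hypergeometric constituents}

In this chapter we find the list \eqref{list}.

\section{The first reductions}

\begin{Theorem}\label{class}
Let $F$ have $n+2\geq4$ distinct zeros and poles. Assume that $\chi(\rho)\leq1$ for each constituent.
Then $F$ is one of the functions \eqref{list}, up to a change of coordinate and a constant factor.
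\end{Theorem}

\begin{pkt}\label{commute}
By Lemma \ref{connected}, there is only one critical value. Let $\iota$ be its local monodromy and
$V\subset\C^\Sigma$ be the image of $1-\iota$. For $\gamma\in G$ let $A_\gamma\in\End(V)$ be
$\gamma$ followed by the orthogonal projection onto $V$. Each constituent meets $V$ in dimension
at most one. Hence:
\begin{enumerate}
\item The operators $A_\gamma$ are normal and commute with each other.
\item If $u$ lies in one constituent, then $(1-\iota)u$ is zero or a common eigenvector of the
$A_\gamma$, and each $(1-\iota)\gamma u$ is a multiple of it if it is not zero.
\end{enumerate}
\end{pkt}

\begin{lemma}
If $\iota^2\neq1$, then $F=(x^m-1)^c$ for a suitable coordinate.
\end{lemma}
\begin{proof}
Let $Z$ be a cycle of $\iota$ of maximal length $m\geq3$, let $Z'$ be any non-trivial cycle, and let
$\gamma Z'\cap Z\neq\emptyset$. Take an eigenvector $v$ of $\iota$ supported on $Z'$, with values of
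modulus one and with an eigenvalue of order $|Z'|$. Since $A_\gamma$ commutes with $\iota$, the
values of $\gamma v$ on $Z$ are $\alpha+\beta\lambda^k$ with $k\in\Z/m$, where $\lambda$ has order
$|Z'|$. The non-zero values of $\gamma v$ are distinct. Hence $\beta\neq0$ and $|Z'|=m$. So these
values form a regular $m$-gon whose non-zero vertices lie on the unit circle. This forces
$\alpha=0$. Indeed, three vertices determine the circle, and for $m=3$ two values of $v$ do not form
an equilateral triangle with 0. Thus $\gamma$ maps $Z'$ onto $Z$ and commutes with $\iota$ there.

Therefore the sets $\gamma Z$ are blocks, and their rotations define an automorphism of $\bP^1$ of
order $m$ which preserves $F$. We get $F=F_1(x^m)$. As $\iota$ fixes each block, $F_1$ is a power
of a M\"obius transformation. The critical points are fixed points of the automorphism, all with
the same multiplier. Since $m\geq3$, there is only one of them. The other fixed point is a zero or
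a pole.
\end{proof}

Now let $\iota$ be an involution. It is a product of $n$ transpositions $(x_i\,y_i)$. We write the
$A_\gamma$ in the basis $x_i-y_i$ and multiply them by 2, which makes them integral.

\begin{remark}\label{symm}
Assume that a cyclic group or a Klein four-group preserves $F$ and permutes the critical points
simply transitively. Then it acts freely on $U$. The quotient has Euler characteristic $-1$, so it
has three punctures. Hence $F$ is the first resp. the second function in \eqref{list}.
\end{remark}

\begin{lemma}
The function $F$ has at most two zeros or at most two poles.
\end{lemma}
\begin{proof}
The algebra $\sH=\End_G(\C^\Sigma)$ is spanned by the components $Z$ of $F(x)=F(y)$. It acts on the
spaces $D_0$ and $D_\infty$ of real divisors of degree zero supported on the zeros resp. the poles.
For $\rho\neq1$ the vanishing of $H^1(\bP^1,j_*\rho)$ yields
$$\dim\rho^{g_0}+\dim\rho^{g_\infty}=\chi(\rho)\leq1.$$
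Thus the $\sH$-modules $D_0\otimes\C$ and $D_\infty\otimes\C$ have no common constituent. The pairing
$\langle D,{\rm div}\,h\rangle=\log|h(D)|$ between $D_0$ and $D_\infty$ satisfies
$\langle ZD,D'\rangle=\langle D,Z^tD'\rangle$. Since $Z^t$ is the adjoint of $Z$ for a scalar product
on $D_\infty$, the pairing defines an $\sH$-linear map. Hence it vanishes. So if two poles are placed
at $0$ and $\infty$, all zeros have the same modulus. Three zeros determine a circle, and any two
poles are symmetric with respect to it. In this case there are at most two poles.
\end{proof}

Replacing $F$ by $1/F$ if necessary, we assume that $g=g_\infty$ has at most two cycles.

\section{The case of two poles}

Let $\Sigma'$ and $\Sigma''$ be the cycles of $g$. Up to a constant, the characteristic function of
$\Sigma'$ lies in one constituent. Assume that some $x_i$ and $y_i$ lie in the same cycle. By
\ref{commute}, the same holds for $\gamma x_i$ and $\gamma y_i$ for all $\gamma$. This property of
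pairs defines a system of blocks, and hence a decomposition $F=F_1\circ F_2$. Here $F_1$ has two poles
and $F_2$ ramifies at the $i$-th critical point. But $F_2$ is totally ramified at both poles of $F$,
so it ramifies nowhere else. Thus we may assume that $x_i\in\Sigma'$ and $y_i\in\Sigma''$ for all $i$.
Then $(1,\ldots,1)$ is a common eigenvector. So each $A_\gamma$ has equal row and column sums.

Since the source of $F$ has genus zero, the $x_i$ and the $y_i$ occur in opposite cyclic orders. We
write $x_i=g^{\alpha_i}x_{i-1}$ and $y_{i-1}=g^{\beta_i}y_i$, where $i\in\Z/n$ and
$\alpha_i,\beta_i$ are the gaps between neighbors. Let $\delta$ be the smallest gap. The column and
row sums of $A_{g^\delta}$ are
$$[\alpha_{i+1}=\delta]+[\beta_i=\delta]\quad\mbox{and}\quad[\alpha_i=\delta]+[\beta_{i+1}=\delta],$$
where a bracket is 1 or 0 according to whether its condition holds.

If all $\alpha_i$ equal $\delta$, the column sums of $A_{g^r}$ for $r=\min\beta_i$ show that all
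$\beta_i$ are equal. Then Remark \ref{symm} applies with a cyclic group. The same holds if all
$\beta_i$ equal $\delta$.

Otherwise $n$ is even, and after a shift of the indices the gaps equal to $\delta$ are exactly the
$\alpha_i$ and $\beta_i$ with even $i$. Let $\delta'$ be the smallest remaining gap. It is smaller
than the sum of two consecutive gaps. Hence the column sums of $A_{g^{\delta'}}$ show that all remaining
gaps equal $\delta'$. Now $A_{g^\delta}$ and $A_{g^{\delta'}}$ are the two perfect matchings of a cycle
of length $n$. They commute only for $n\leq4$. The maps $x_i\leftrightarrow y_{k-i}$ with odd $k$
preserve the gaps. They generate a group of order 2 or a Klein four-group, and Remark \ref{symm}
applies.

\section{The case of one pole}

We identify $\Sigma$ with $\Z/\deg F$ such that $g(x)=x+1$, and we draw it on a circle. The pairs
$\{x_i,y_i\}$ are chords, which do not cross because the genus is zero. Let $\xi=e^{2\pi i/\deg F}$.
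The function $\xi^x$ belongs to a simple eigenvalue of $g$, so it lies in one constituent. We put
$\phi(x)=\xi^x-\xi^{\iota x}$. By \ref{commute}, for each $r$ there is a constant $\lambda_r$ with
\begin{equation}\label{eig}
\phi(x+r)-\phi(y+r)=\lambda_r\phi(x)\quad\mbox{for all chords }\{x,y\}.
\end{equation}

\begin{pkt}\label{star}
Assume that all chords have the same length. Then they are of the form $\{x-l,x\}$ and cut off
disjoint arcs. Let $r$ be the smallest gap between consecutive arcs. By \eqref{eig}, the quotient
$\phi(x+r)/\phi(x)$ is the same for all chords. It is non-zero for one of them. Hence all these gaps
equal $r$, and Remark \ref{symm} applies with a cyclic group.
\end{pkt}

Now let $\delta$ be the smallest distance between two endpoints of chords.

\begin{pkt}\label{nested}
Assume that some chord $\{x,y\}$ satisfies $\iota(x+\delta)=y-\delta$ and $\iota(y+\delta)=x-\delta$.
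This determines $\lambda_\delta$, and \eqref{eig} becomes
$$\xi^{\iota(x'+\delta)}-\xi^{\iota(y'+\delta)}=\xi^{y'-\delta}-\xi^{x'-\delta}
\quad\mbox{for all chords }\{x',y'\}.$$
Thus $\iota(y'+\delta)=x'-\delta$ implies $\iota(x'+\delta)=y'-\delta$. By induction one obtains the
parallel chords $\{x+k\delta,y-k\delta\}$ on both sides of $\{x,y\}$. By the minimality of $\delta$,
the last chord on each side cuts off an arc of length $\delta$ or $2\delta$, and there are no other
chords. So $\iota$ is a reflection on $x+\delta\Z$ and is trivial elsewhere. This is the monodromy of
$(T_m\pm1)^\delta$ with $m=\deg F/\delta$.
\end{pkt}

It remains to show that \ref{star} or \ref{nested} applies. For chords $i$ and $k$ we write $i\to k$ if
$x\in i$ and $x+\delta\in k$ for some $x$. Since $n\geq2$ and chords do not cross, this holds for at
most one $x\in i$. Hence $A_{g^\delta}$ has entries $\pm1$ at the arrows and 0 elsewhere. By normality,
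each chord has as many predecessors as successors. Moreover two chords with exactly one common
predecessor have a common successor.

First assume that no chord has two successors. By \eqref{eig} one has $\lambda_\delta\neq0$, so each
chord has exactly one successor. Then $A_{g^\delta}$ is a signed permutation matrix and
$|\lambda_\delta|=1$. Let $\{x-l,x\}$ be a chord such that $x+\delta$ is an endpoint. We get
$\iota(x+\delta)=x+\delta\pm l$, and the minus sign would give a second arrow. Thus
$\lambda_\delta=-\xi^{l+\delta}$. So $l$ is the same for all chords, and \ref{star} applies.

Now let $i=\{x,y\}$ have the two successors $k\ni x+\delta$ and $k'\ni y+\delta$. If both differ from
$i$, they lie on opposite sides of $i$. Then $i$ is their only common predecessor and their only
possible common successor. So $k\to i$ and $k'\to i$, and \ref{nested} applies.

Finally let $k=i$, which means $y=x+\delta$. The second predecessor $k''$ of $i$ contains $x-\delta$. If
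$k''=k'$, then \ref{nested} applies. Otherwise $k''\to k'$ is impossible, since these chords would
cross. Hence $i$ and $k'$ have a common successor, which can only be $k'$. So
$k'=\{y+\delta,y+2\delta\}$. This chord has two predecessors, and we can repeat the argument with it.
Either \ref{nested} applies at some step, or all chords have length $\delta$. This finishes the proof of
Theorem \ref{class}.

\chapter{Isogenies of bounded norm}

We return to the sequence of Construction \ref{torus}. In this chapter $A\ll A'$ means
$|A|\leq c|\Delta(s)|^{-c}A'$ with a constant $c$ independent of $p$, $a$ and $s\in\T$.

\section{Reduced bases}

Let $R$ be the ring generated over $\Z$ by the characters of $\T$ and by $1/\Delta$. The cohomology
groups of our local systems are specializations of one free $R$-module of rank $n$. Its intersection
form is perfect by Poincar\'e duality. Let $(\cdot,\cdot)$ denote the Hodge scalar product at $(a,s)$.

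\begin{lemma}\label{basis}
Each sequence of points $a\in\sM(\C)$ has a subsequence, contained in a sector of one plumbing chart of
$\overline{\sM}_{0,N}$, with the following property. There are a fixed $R$-basis $x_1,\ldots,x_n$ and
numbers $0<t_1\leq\ldots\leq t_n$, depending on $a$ but not on $s$, such that
$$\prod t_i=1\quad\mbox{and}\quad(x_i,x_k)\ll\min(t_i,t_k)^2.$$
\end{lemma}
\begin{proof}
We may assume that $a$ converges in $\overline{\sM}_{0,N}$. Then $U_a$ is a union of compact pieces
of bounded geometry and of flat cylinders with coordinates $(\tau,\theta)$. The cylinders are the
neighborhoods of the punctures and the necks, whose lengths $l_f$ tend to infinity. We call a neck or a
piece \emph{neutral} if its monodromy is trivial for all $s\in\T$. Let $\sG$ be the graph whose edges
are the neutral necks. Its vertices are the neutral pieces and one further vertex, which stands for all
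other pieces. We choose a spanning tree of minimal total length, and we may assume that it does not
depend on $a$. For an edge $\epsilon$ outside this tree, all edges of its fundamental cycle have length
at most $l_\epsilon$.

By the Mayer-Vietoris sequence, the cohomology is a successive extension of $H^1(\sG)$, of the images of
$H^1_c\to H^1$ for the pieces which are not neutral, and of $H_1(\sG)$. Accordingly we obtain a basis,
represented by closed forms $\xi_i$ of three kinds:
\begin{enumerate}
\item Forms supported in one piece which is not neutral. We put $t_i=1$.
\item For each $\epsilon$, a form which is $\pm d\theta/2\pi$ on the necks of the fundamental cycle and
zero on the other cylinders. We put $t_i=l_\epsilon^{1/2}$.
\item For each $\epsilon$, a form which is $\beta_fd\tau$ on each neutral neck $f$ and is cut off in the
adjacent collars. The $\beta_f$ are the currents in the network $\sG$ with resistances $l_f$ (corrected
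by the collars) and a unit voltage source in $\epsilon$. They satisfy Kirchhoff's law,
$|\beta_f|\leq1/l_\epsilon$ and $l_f|\beta_f|\leq1$. We put $t_i=l_\epsilon^{-1/2}$.
\end{enumerate}
Let $c_i=\min(1,t_i^2)$. On the pieces we have $\xi_i\ll c_i$. Integration over the necks now gives
$(\xi_i,\xi_k)_{L^2}\ll\min(t_i,t_k)^2$.

Let $\xi_i+du_i$ be the harmonic representative. Then $\|du_i\|^2=-(\xi_i,du_i)_{L^2}$. The form $\xi_i$
is coclosed on the cylinders. Thus by partial integration the right hand side is a sum of functionals
of the restrictions of $u_i$ to the pieces. They have norm $\ll c_i$ on the Sobolev spaces $W^{1,2}$. On
a neutral piece the functional vanishes on the constants by Kirchhoff's law. On any other piece one has
$\|u_i\|\ll\|du_i\|$. Hence Poincar\'e's inequality yields $\|du_i\|\ll c_i$. The claim follows from
$(x_i,x_k)=(\xi_i,\xi_k)_{L^2}-(du_i,du_k)_{L^2}$.
\end{proof}

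\section{The number of isogenous fibers}

\begin{proposition}\label{isog}
There is a number $B$, depending only on $\nu$, with the following property. Fix an integer $r\geq1$.
For large $p$ and every $a\in\sM(\C)$ there are at most $B$ points $a'$ which admit a
$\Z[\zeta]$-linear isogeny $\varphi:J_a\to J_{a'}$ with $\varphi^\dagger\varphi=r$.
\end{proposition}
\begin{proof}
We claim that for large $p$ each constituent of $f_{a'}$ with $\chi>0$ is a translate of a constituent of
$f_a$. By Lemma \ref{connected}, each ratio of critical values of $f_{a'}$ is then a product of at most
$n$ ratios of critical values of $f_a$. So the Riemann existence theorem gives the bound $B$.

Assume that the claim fails along a subsequence of tuples $(p,a,a',\varphi)$. We pass to further
subsequences without comment. Lemma \ref{basis} gives $x_i,t_i$ for $a$ and $x_i',t_i'$ for $a'$. Let
$\Phi$ be the matrix of $\varphi$ in these bases. Up to a fixed power of $\Delta(d/p)$ its entries lie in
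$\Z[\zeta]$. Its Galois conjugates describe $\varphi$ at the points $s\in H_p\setminus\{0\}$.

\emph{Step 1: One has $\Phi\ll1$.} The Gram determinant of the $x_i$ has the same modulus as their
intersection determinant, which is a unit of $R$. Hence the Gram-Schmidt vectors have lengths comparable
with the $t_i$, and the unipotent change of basis is $\ll1$. In the resulting orthonormal bases
$\varphi/\sqrt r$ is unitary. This gives $\Phi_{ik}\ll t_k/t_i'$. We may assume that all ratios of the
$t_i$ and $t_i'$ converge in $[0,\infty]$. If $t_k/t_i'\to0$, then $\Phi_{ik}=0$, since an algebraic
integer with small conjugates vanishes. As $\Phi$ is invertible and $\prod t_i=\prod t_i'$, the numbers
$t_i$ and $t_i'$ are comparable. Moreover $\Phi$ is block triangular for the blocks of comparable $t_i$. A
block triangular unitary matrix is block diagonal. Hence $\Phi\ll1$.

\emph{Step 2: Interpolation.} Let $\alpha=\sum_{k\in\Z/p}c_k\zeta^k$ be an element of $\Z[\zeta]$ with
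bounded conjugates. We may assume that 0 is the median of the $c_k$. Then
$${\rm tr}(\alpha\bar\alpha)=\sum_{k<k'}(c_k-c_{k'})^2\geq\frac p4\sum_kc_k^2.$$
So $\alpha$ is a sum of a bounded number of terms $\pm\zeta^k$ (compare \cite{Ca}). We apply this to the
entries of $\Delta^c\Phi$, and we append the occurring exponents $k$ to the vector $d$. As in Construction
\ref{torus}, the multiples of the extended vector $d/p$ become equidistributed in a torus $\tilde\T$,
which maps onto $\T$. We obtain one matrix $Y$ of trigonometric polynomials on $\tilde\T$, divided by
$\Delta^c$, whose values at these multiples are the conjugates of $\Phi$. By density $Y^\dagger Y=r$. So
$Y$ is invertible where $\Delta\neq0$.

\emph{Step 3: For large $p$, the matrix $Y$ respects the Hodge structures of $a$ and $a'$ wherever
$\Delta\neq0$.} Choose a compact box in each of the finitely many components of
$\{\Delta\neq0\}\subset\tilde\T$. The Gau\ss-Manin connection has logarithmic poles along the boundary
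of $\overline{\sM}_{0,N}$. If one lifts $s$ to $\mu\in L_\R$, its residues have the eigenvalues $0$ and
$\pm\mu_S$. On a box $\mu_S$ is identically zero or nowhere integral. Hence the periods are finite sums of
products of powers $z^{\pm\mu_S}$, integral powers and logarithms of the plumbing parameters $z$, and
functions which are analytic in $\mu$ and in all coordinates of the chart. Thus the condition
that $Y$ maps the Hodge filtration of $a$ to that of $a'$ is definable in the o-minimal structure
$\R_{\rm an,exp}$ (see \cite{vdDM}), jointly in $a$, $a'$ and the point of the box.

For a definable family of subsets of a box there is an $\epsilon>0$ such that each $\epsilon$-dense
member has interior points (see \cite{YC}). So for large $p$ the condition holds on an open subset of each
box, and by analyticity on each component. Since $Y$ has rational coefficients, it respects the conjugate
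filtrations, too.

\emph{Step 4.} Some multiple $m\nu$ lifts to a cocharacter of $\tilde\T$. By the choice of $\nu$, the
function $\Delta$ does not vanish identically on this circle. The restriction of $Y$ is an isomorphism
$H(f_a^m)\to H(f_{a'}^m)$, to which Proposition \ref{corr} applies. The components of
$f_{a'}^m(y)=cf_a^m(x)$ are components of curves $f_{a'}(y)=c'f_a(x)$. They can map the summand of a
constituent of $f_a$ only to summands of its translates. Since $Y$ is surjective, the claim holds for
large $p$, contrary to our assumption.
\end{proof}

\chapter{The reduction of a $CM$ fiber}

We put $e=(n!B)!$ and $\eta=1/(20eN^2)$, and we fix a prime $\ell>1+2/\eta$. In Section \ref{collision}
we will need one more lower bound for $\ell$, which depends only on $\T$ and $\nu$. Let $K_0$ be the
fraction field of $W(\bar{\mathbb F}_\ell)$, and let $K=K_0(\varpi)$ with $\varpi^e=\ell$. This field
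contains each extension of $K_0$ of degree at most $n!B$. We normalize $\ord(\ell)=1$ and $|\ell|=1/\ell$,
and we embed $\bar\Q$ into $\bar K$. From now on $C_a$ is the $CM$ cover of our sequence, and $E$ is as
in \ref{stable}.

\section{The ramification of the branch points}

\begin{proposition}\label{ramif}
For large $p$ one has $a\in\sM(K)$.
\end{proposition}
\begin{proof}
Let $E'$ be the field generated by all images of $E$ in $\bar\Q$. Let $O$ be the ring of integers of its
completion at our place and $\mathfrak m$ be the maximal ideal. Each image of $E$ has degree at most $n$
over $\Q(\zeta)$. Hence the ramification index of $O$ divides $n!$. It suffices to show that the orbit of
$a$ under the inertia group $I$ of $E'$ has at most $B$ elements.

We use the main theorem of complex multiplication (see \cite{Mi}). Let $T$ be the $\ell$-adic Tate module
of $J_a$. The reflex norm on $O^*$ has the form
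$$\Nm(u)=\prod_\tau\big(\tau(u)\pi_\tau+1-\pi_\tau\big)\in(E\otimes\Q_\ell)^*,$$
where $\tau$ runs through the embeddings of $O$ into $\bar\Q_\ell$ and the $\pi_\tau\in E\otimes\bar\Q_\ell$
are idempotents. Let $\gamma\in I$ correspond to $u\in O^*$ under the Artin map. Then there is an
$E$-linear quasi-isogeny $\alpha:J_a\to J_{\gamma a}$ with $\alpha\circ\Nm(u)=\gamma$ on $T$ and
$\alpha=\gamma$ on all other Tate modules. The latter property implies $\alpha^\dagger\alpha=1$. Let
$\|\cdot\|$ be the operator norm defined by $T$. By Proposition \ref{isog} with $r=\ell^{4n}$, we get:
\begin{equation}\label{few}
\mbox{The $\gamma$ with $\|\Nm(u)^{-1}\|\leq\ell^{2n}$ give at most $B$ points $\gamma a$.}
\end{equation}
We also use the following consequence of the Cayley-Hamilton theorem. If $h\in E\otimes\Q_\ell$ has norm at
most $c\geq1$ and eigenvalues of modulus at most $\beta\leq1$, then $\|h^k\|\leq c^{n-1}\beta^{k-n+1}$ for
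$k\geq n-1$.

First we show that $\Nm(1+\mathfrak m)$ stabilizes $T$. Otherwise this pro-$\ell$ group contains an element
$g$ with $gT\neq T=g^\ell T$. The element $h=(g^\ell-1)/\ell$ has norm at most $\ell$ and eigenvalues of
modulus at most $\ell^{-1/n!}$. The series $g=\sum\binom{1/\ell}k\ell^kh^k$ shows that $\|g\|\leq\ell^n$.
The same holds for all powers of $g$. Let $\gamma$ be a corresponding element of the wild inertia group.
Assume that $\gamma^ia=a$. The points of $J_a$ killed by $1-\zeta$ are generated by differences of
ramification points, so $\gamma^i$ acts on the $p$-adic Tate module through a pro-$p$ group. Hence it acts
trivially. Then its quasi-isogeny is the identity and $g^iT=T$. Thus $a,\gamma a,\ldots,\gamma^{\ell-1}a$ are
distinct. This contradicts \eqref{few}, since $\ell>B$.

By taking logarithms on $1+\ell O$, we now get $\|\sum_\tau\tau(x)\pi_\tau\|\leq1$ for all $x\in\ell O$. The
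different of $O$ divides $\ell$. Hence a dual basis yields $\|\pi_\tau\|\leq\ell^2$. On each eigenspace of
$\zeta$, a minimal idempotent of the algebra generated by the $\pi_\tau$ is a product of fewer than $n$
factors $\pi_\tau$ or $1-\pi_\tau$. Each $\Nm(u)^{-1}$ is a combination of these minimal idempotents with unit
coefficients. So \eqref{few} applies to all $\gamma\in I$.
\end{proof}

\section{The branch points do not collide}\label{collision}

\begin{proposition}\label{good}
For large $p$ the points $a_1,\ldots,a_N$ are distinct modulo $\varpi$.
\end{proposition}

Assume the contrary. Then the stable reduction of $(\bP^1,a)$ is a tree of lines with at least one edge. We
fix an edge with vertices $v$ and $w$. Let $S$ be the set of branch points on the side of $w$. The edge is an
annulus $|\varepsilon|<|z|<1$ with $\varepsilon\in K$, where $S$ lies in $|z|\leq|\varepsilon|$.

By \cite{ST}, the Jacobian $J_a$ has potentially good reduction. Hence $p\nmid d_S$, since otherwise the $p$
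annuli over our edge would give loops. This holds for each edge. So the reduction of $C_a$ is a tree of
smooth cyclic covers $C_u$ with $n_u+2$ branch points. For $s\in H_p\setminus\{0\}$ let $\mu=\langle s\rangle$.
The Berthelot-Ogus isomorphism \cite{BO} identifies $D(a,\mu)\otimes\bar K$ with
$\bigoplus_uD_{s,u}\otimes\bar K$, where $D_{s,u}$ is an eigenspace of the crystalline cohomology of $C_u$.
The component of a form in $D_{s,u}\otimes \bar K$ is the Monsky-Washnitzer class of its restriction. The
crystalline lattices define norms. Let $|\omega|_u$ be the Gau\ss\ norm of a form along $C_u$. Let $h_u(s)$ be
the Hodge number of $D_{s,u}$, so that $h_u(s)+h_u(-s)=n_u$.

\begin{definition}
The point $s$ is \emph{admissible} if $\ord(\mu_{S'}+r)\leq\eta|r|$ for all $r\in\Z$ and all sets $S'$ with
$p\nmid d_{S'}$.
\end{definition}

As $s$ varies, the integers $p\mu_{S'}$ are distinct and lie in $(0,Np)$. So at most $Np/\ell^k+1$ points
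satisfy $\ord(\mu_{S'}+r)\geq k$, and none does if $\ell^k>p(N+|r|)$. We sum over $r$ and $S'$. The proportion
of points which are not admissible is then at most $c(N,\eta)/\ell+o(1)$ for $p\to\infty$.

\begin{lemma}\label{reduce}
Let $s$ be admissible and $\omega\in\Fil(a,\mu)\otimes\bar K$ with $|\omega|_u\leq1$. Then the component of
$\omega$ at $u$ is integral. It reduces to the class of the meromorphic form $\bar\omega$ on $C_u$.
\end{lemma}
\begin{proof}
Take a coordinate $x$ over $K$ for the line $u$. Let $S_c$ be the set of branch points in the residue disc of a
finite point $c\in W(\bar{\mathbb F}_\ell)$, and let $w_u=\prod(x-c)^{-\mu_{S_c}}$. The binomial series give
$\omega=\sum_{m\geq0}g_mw_udx$. Here $g_m$ has Gau\ss\ norm at most $|\varpi|^m$, poles of order at most $m$ at
the points $c$, and degree at most $m+n$. We lower the poles to reach the basis $x^kw_udx$ with $k<n_u$. At each
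special point this requires one division by each of certain numbers $\mu_{S'}+r$ with $|r|\leq m+2N$. For
$|r|\le 2N$ these numbers are units, which also shows that this basis spans the crystalline lattice. For $m\geq1$
their total valuation is at most
$$N\Big(\eta+\frac2{\ell-1}\Big)(m+2N)<\frac me.$$
Hence the terms with $m\geq1$ reduce to zero.
\end{proof}

We write the eigenspace as $D'\oplus D''$ according to the sides of $v$ and $w$. The Pl\"ucker vector of a
subspace of dimension $h$ has components $P_k\in\bigwedge^{h-k}D'\otimes\bigwedge^kD''$. Let $\Pi(s)$ be the set
of all finite differences $\ord P_k-\ord P_{k'}$ for all $E$-stable subspaces. These subspaces are defined over
$K$, since $K$ splits $E$. The crystalline Frobenius commutes with $E$, respects the components $C_u$, and its
cokernel is killed by $\ell$. Thus:

\begin{pkt}\label{pi}
The set $\Pi(s)$ is contained in $\frac1e\Z$ and has at most $M=2^n(n+1)^2$ elements. Each element of
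$\Pi(\ell s)$ has distance at most $n$ from $\Pi(s)$.
\end{pkt}

\begin{lemma}\label{slope}
Let $s$ be admissible with $h_v(s)>0$ and $h_w(-s)>0$. Let $\alpha=\alpha(s)\in(0,1)$ represent $-s_S$. Then
$\alpha\cdot\ord\,\varepsilon\in\Pi(s)$.
\end{lemma}
\begin{proof}
The Hodge filtration has a basis of regular differentials $\omega_i$ and $\eta_1,\ldots,\eta_k$ on the
semistable model, whose reductions are bases on the side of $v$ resp. $w$ and vanish on the other side. We choose
a complement of the span of the $\eta_j''$ in the lattice of $D''$. By subtracting combinations of the $\eta_j$, we
arrange that each $\omega_i''$ lies in this complement.

On the annulus one has $\omega_i=\sum_mc_mz^{m+\alpha}dz/z$ with $|c_m|\leq1$. Let $\kappa$ be the maximum of
$|\omega_i|_u$ on the side of $w$. Assume that $\kappa>|\varepsilon|^\alpha$. After division by a constant of
modulus $\kappa$, the terms with $m\geq0$ reduce to zero at $|z|=|\varepsilon|$. So we get a non-zero holomorphic
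form on the side of $w$. By Lemma \ref{reduce}, this contradicts our normalization. Hence
$\|\omega_i''\|\leq\kappa\leq|\varepsilon|^\alpha$.

Since $h_v(s)>0$, some $\omega_i$ has $|c_0|=1$. Put $z'=z/\varepsilon$. The reduction of
$\varepsilon^{-\alpha}\omega_i$ on $C_w$ has the polar part $\bar c_0z'^\alpha dz'/z'$ at the node and no other
pole. Since $h_w(-s)>0$, there is a holomorphic form on $C_w$ with leading term $z'^{-\alpha}dz'/z'$. The residue
pairing of these two forms is not zero. Thus $\|\omega_i''\|=|\varepsilon|^\alpha$.

Now $\|P_k\|=1$. In $P_{k+1}$ the terms with exactly one factor $\omega_i''$ have the total norm
$\max\|\omega_i''\|=|\varepsilon|^\alpha$. All other terms contain at least two such factors.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
By smoothing the node between $C_v$ and $C_w$, one gets a family of cyclic covers with at least four branch points
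and with Hodge numbers $h_v(s)+h_w(s)$. By Torelli's theorem, some eigenspace of this family is not of pure type.
Hence there is a point $s$ with $h_v(s)>0$ and $h_w(-s)>0$. These two conditions hold on a whole component $\Theta$
of $\{\Delta\neq0\}\subset\T$. Let $\theta>0$ be the smallest measure of such a component. We require $\ell$ to be so
large that $c(N,\eta)/\ell<\theta/4$. Then for large $p$ the admissible points in $\Theta$ have a proportion of at
least $\theta/2$ in $H_p$.

The number $\alpha(s)$ has the denominator $p$. So Lemma \ref{slope} and \ref{pi} show that
$\ord\,\varepsilon\geq p/e$.

Fix $k$ with $k\theta/2>M+1$. By averaging, a proportion of at least $1/k$ of all $s$ has the property that more than
$M$ of the points $s,\ell s,\ldots,\ell^{k-1}s$ are admissible and lie in $\Theta$. For $t\neq t'$ the values
$(\ell^t-\ell^{t'})s_S$ are equidistributed. Hence we can choose such an $s$ for which the numbers $\alpha(\ell^ts)$
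have mutual distances at least $1/(4k^3)$. By Lemma \ref{slope} and \ref{pi}, two of the numbers
$\alpha(\ell^ts)\ord\,\varepsilon$ have distance at most $kn$ from the same element of $\Pi(s)$. Thus
$p/(4ek^3)\leq2kn$, which is false for large $p$.
\end{proof}

\chapter{The Frobenius map and the complete list}

Let $\sigma$ be an automorphism of $\bar K$ which extends the Frobenius of $K_0$ and fixes $\varpi$. By Propositions
\ref{ramif} and \ref{good}, all pairs $(\sigma^ta,\sigma^{t+1}a)$ lie in the affinoid given by
\begin{equation}\label{aff}
|a_i|\leq1,\quad|a_i-a_k|=1,\quad|a_i'-a_i^\ell|\leq|\varpi|\qquad(i\neq k,\ \ i,k<N).
\end{equation}
This affinoid does not depend on $p$.

\section{The analytic dependence on the exponents}

The following lemma is a case of the Boyarsky principle \cite{Dw}. We include the short proof.

\begin{lemma}\label{frob}
Let $\kappa\in\{0,\ldots,\ell-1\}^N$. There is a matrix $\Psi_\kappa(a,a',\mu')$ of rigid analytic functions on the
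product of \eqref{aff} and the polydisc $|\mu_i'|\leq1$ with the following property. Let $a'=\sigma a$, let $\mu'$
represent a point of $H_p\setminus\{0\}$, and let $\mu=\ell\mu'-\kappa$. Then $\Psi_\kappa$ is the matrix of the
isomorphism $D(a,\mu)\to D(a',\mu')$ given by the trace of the relative Frobenius.
\end{lemma}
\begin{proof}
We use the Frobenius lift $z=x^\ell$. The polynomial $G_i=(x-a_i)^\ell-(z-a_i')$ has degree less than $\ell$ and is
divisible by $\varpi$. With products over $i<N$, one has
$$w_\mu(x)=w_{\mu'}(z)\prod(x-a_i)^{\kappa_i}\prod\Big(1+\frac{G_i}{z-a_i'}\Big)^{-\mu_i'}.$$
The trace sends $x^rdx/x$ to $z^{r/\ell}dz/z$ if $\ell|r$, and to zero otherwise. So it sends $x^kw_\mu dx$ with $k<n$ to
$$\sum_m\prod_i\binom{-\mu_i'}{m_i}\frac{Q_m(z)}{\prod(z-a_i')^{m_i}}\,w_{\mu'}dz.$$
Here $Q_m$ is divisible by $\varpi^{|m|}$, does not depend on $\mu'$, and has degree less than $n+|m|$. The partial
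fraction decomposition is integral on \eqref{aff}. It consists of a polynomial of degree less than $n$ and of terms
$(z-a_i')^{-r}$ with $r\leq m_i$. Let $\nabla_i$ be the Gau\ss-Manin derivative with respect to $a_i'$, where all finite
branch points are treated as variables. Then
$$\binom{-\mu_i'}{m_i}\frac{w_{\mu'}dz}{(z-a_i')^r}
=\pm\frac{(\mu_i'+r)\cdots(\mu_i'+m_i-1)}{m_i!}\,\nabla_i^r(w_{\mu'}dz).$$
The exact form $d\big(w_{\mu'}\prod_{k\neq i}(z-a_k')\big)$ shows that the matrix of $\nabla_i$ is a polynomial in $\mu'$
with integral coefficients. Hence the $m$-th term is a polynomial in $\mu'$ of norm at most
$|\varpi|^{|m|}/\prod|m_i!|$. This tends to zero, since $e<\ell-1$.
\end{proof}

The relative Frobenius commutes with endomorphisms. Thus $\Psi_\kappa$ maps $E$-stable subspaces to subspaces which are
stable under the conjugate algebra.

\begin{lemma}\label{identity}
Let $A$ be an affinoid algebra over $K$ and $G\in A\langle\mu_1,\ldots,\mu_k\rangle$. There is a number $m$ with the
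following property. If $z$ is a $K$-point of $A$ and $G(z,\cdot)$ has a zero in each class of $\Z_\ell^k$ modulo
$\ell^m$, then $G(z,\cdot)=0$.
\end{lemma}
\begin{proof}
The ideal generated by the values $G(\cdot,\mu)$ with $\mu\in\Z_\ell^k$ is generated by finitely many of them, say
$g_i=G(\cdot,\mu^{i})$. It is closed, and $G$ vanishes modulo this ideal. So $G=\sum g_iG_i$ with
$G_i\in A\langle\mu_1,\ldots,\mu_k\rangle$. For large $m$ and $\mu\equiv\mu^i$ mod $\ell^m$ this gives
$$|G(z,\mu)-g_i(z)|\leq\ell^{-1}\max_j|g_j(z)|.$$
Hence the assumption forces $g_j(z)=0$ for all $j$.
\end{proof}

\section{The periodicity of the Hodge filtration}

\begin{proposition}\label{period}
Let $m_0=(2^n)!$ and let $p$ be large. For each chamber $P$ and each $\mu$ with non-integral coordinates in the affine
span of $P$, one has
$$\Fil(a,\mu+m_0\nu)=\Fil(a,\mu).$$
\end{proposition}
\begin{proof}
A \emph{cell} of depth $r$ is a connected component $\Omega$ of the preimage of a chamber under $\ell^r:\T\to\T$. It maps
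onto this chamber. For $s\in\Omega$ and $0\leq t\leq r$, the point $\ell^ts$ lies in a chamber. The vectors
$\mu^{(t)}=\langle\ell^ts\rangle$ satisfy $\mu^{(t)}=\ell\mu^{(t-1)}-\kappa^{(t)}$, where $\kappa^{(t)}$ depends only on
$\Omega$. Let $\lambda+L_\R$ be the affine span of $\Omega$. We use these formulas to define $\mu^{(t)}$ for all
$\mu=\mu^{(0)}\in\lambda+L\otimes\Z_\ell$, and we put
$$F_t(\mu)=\Psi_{\kappa^{(1)}}\cdots\Psi_{\kappa^{(t)}}\,\Fil(\sigma^{-t}a,\mu^{(t)})\subset K^n.$$
We call $t$ and $t'$ equivalent if $F_t$ and $F_{t'}$ coincide over the field of meromorphic functions of $\mu$. For
equal dimensions this means that certain minors vanish identically in $\mu$. Let $c(\Omega)$ be the number of classes in
$\{0,\ldots,r\}$.

For cells of bounded depth and large $p$ we have $c(\Omega)\leq2^n$. To see this, take the product of those minors which
do not vanish identically for our point $a$. By Lemma \ref{frob}, it is a specialization of one of finitely many analytic
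functions, which do not depend on $p$. By \ref{dense} and Lemma \ref{identity}, it is non-zero at $\mu=\langle s\rangle$
for some $s\in H_p\cap\Omega$. At this point inequivalent indices give different $E$-stable subspaces of $D(a,\mu)$, and
\ref{stable} gives the bound.

We choose $r_0$ such that for all chambers $P$ and $P'$ there is a $\lambda_0\in\Z^N$ with
$$P+\lambda_0+k\nu\subset\ell^{r_0}P'\qquad\mbox{for }k=0,\ldots,2^n.$$
The number $c$ does not decrease when one passes to a deeper cell inside a given cell. Hence there is a cell $\Omega$ of
depth $r<2^nr_0$ such that $c(\Omega')=c(\Omega)$ for all cells $\Omega'\subset\Omega$ of depth $r+r_0$.

Let $P'=\ell^r\Omega$. Then $\Omega$ contains cells $\Omega_0,\ldots,\Omega_{2^n}$ of depth $r+r_0$ with
$$\mu^{(r+r_0)}=\ell^{r_0}\mu^{(r)}-\lambda_0-k\nu\quad\mbox{on }\Omega_k.$$
For each $\Omega_k$ the last subspace $F_{r+r_0}$ coincides with one of $F_0,\ldots,F_r$. So it is the same for two
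indices $k\neq k'$. We evaluate this identity at all $\mu\in\langle s\rangle+L$ for one $s\in H_p\cap\Omega$. At these
points both products of matrices $\Psi$ describe the same isomorphism, namely the trace of the iterated Frobenius on one
eigenspace. With $a'=\sigma^{-r-r_0}a$, we conclude that
$$\Fil(a',\mu')=\Fil\big(a',\mu'+(k-k')\nu\big)$$
for all $\mu'$ in a coset of $\ell^{r+r_0}L$. This coset is Zariski dense in the affine span of $P$. The condition is
algebraic over $\Q$ in $(a',\mu')$. Hence it holds on the whole span, and it holds for the Galois conjugate $a$ of $a'$.
Finally $k-k'$ divides $m_0$.
\end{proof}

\section{The proof of the main theorem}

\begin{proposition}\label{hyper}
For large $p$ each constituent of $F=f_a^{m_0}$ satisfies $\chi(\rho)\leq1$.
\end{proposition}
\begin{proof}
Let $u$ be a variable, and let $\mathfrak M$ be the de Rham cohomology of $U_a$ over $\C(u)$ twisted by $F^{-u}$. It
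carries the shift $\omega(u)\mapsto F^{-1}\omega(u+1)$. It is the Mellin transform of the $\mathcal D$-module $F_+\sO$ on
$\C^*$, that is, its localization with respect to the polynomials in $t\partial_t$ (see \cite{LS}). Hence each subspace
which is invariant under the shift is the localization of a submodule of $F_+\sO$. This module is semisimple with
endomorphism algebra $\sH=\End_G(\C^\Sigma)$. So such a subspace is the image of an idempotent of $\sH$.

The circle $u\mapsto um_0\nu$ in $\T$ is a union of finitely many points and of intervals, each contained in a chamber. On
such an interval one has $\langle um_0\nu\rangle=um_0\nu-\lambda$ with a fixed $\lambda\in\Z^N$. By Proposition
\ref{period}, the subspace $\Fil(a,um_0\nu-\lambda)\subset\mathfrak M$ is invariant under the shift. It is also stable
under $\sH$, since correspondences respect Hodge filtrations. Hence it is a sum of isotypic components. So for almost
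all $q$ on the unit circle the specialization of each $H(\rho)$ is of pure type $(1,0)$ or $(0,1)$.

Thus Proposition \ref{corr} applies to every endomorphism of $H(\rho)$, extended by zero to $H(F)$. It shows that
$\End\,H(\rho)$ is spanned by maps induced by isomorphisms between $\rho$ and its translates. Let $\chi(\rho)>0$. The
translations which preserve $\rho$ act freely on its singular points, so there are at most $\chi(\rho)$ of them. By
Schur's lemma we obtain $\chi(\rho)^2\leq\chi(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{easy}, it remains to exclude the sequence of Construction \ref{torus}. Let $p$ be large. By Proposition
\ref{hyper} and Theorem \ref{class}, the function $f_a^{m_0}$ is one of the functions \eqref{list} for a suitable
coordinate. This fixes the position of the points $a_i$. For this position, the shape of the function is expressed by
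relations of the form $\nu_i=\nu_k$ or $\nu_i=2\nu_k$. By the choice of $\nu$, these relations belong to $\Lambda$. Hence
$d$ satisfies them, too. So the cover $C_a$ is on the list, which is the desired contradiction.
\end{proof}

\end{document}
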